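\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\SS{\mathbb{S}}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\Ai{\operatorname{Ai}}
\def\Bi{\operatorname{Bi}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{An Asymptotically Sharp Bound for the Ratios of Consecutive Dirichlet Eigenvalues of a Domain in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{description}
\item[Mathematics Subject Classification:] Primary 35P15, Secondary 47A60, 33C10.
\item[Keywords and phrases:] Dirichlet Laplacian, Payne--P\'olya--Weinberger conjecture, consecutive eigenvalues, matrix center of mass, Airy function.
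\item[Short title:] The PPW Conjecture in High Dimensions
\end{description}

\begin{abstract}
The Dirichlet eigenvalues of a bounded open set in $\RR^n$ satisfy $\lambda_{m+1}/\lambda_m\le 1+4/n$. The Payne--P\'olya--Weinberger conjecture replaces this bound by the value of $\lambda_2/\lambda_1$ for a ball, which is $1+4/n-c_*n^{-5/3}+O(n^{-2})$ with $c_*=7.855\ldots$. We prove the conjecture up to an error $o(n^{-5/3})$, uniformly over all domains and all indices $m\le e^{o(n)}$. The constant $c_*$ is optimal for every $m$. With no restriction on $m$ we prove that $\lambda_{m+1}/\lambda_m\le 1+4/n-6n^{-5/3}$ in all large dimensions, so the best universal bound has a correction term of exactly the conjectured order. The main tool is a center of mass whose coordinates are noncommuting $m\times m$ matrices. The conjecture in its exact form is not settled here.
\end{abstract}

\section{Introduction}

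Let $\lambda_1\le\lambda_2\le\cdots$ be the Dirichlet eigenvalues of $-\Delta$ on a bounded open set $\Omega\subset\RR^n$. The inequality of Payne, P\'olya, and Weinberger \cite{PPW}, extended to $n>2$ by Thompson \cite{Th}, reads
\begin{equation}\label{eq:ppw}
\lambda_{m+1}/\lambda_m\le 1+4/n,\qquad m=1,2,\dots.
\end{equation}
The PPW conjecture (see \cite{A99}) is that
\begin{equation}\label{eq:conj}
\lambda_{m+1}/\lambda_m\le K_n:=j_{n/2,1}^2/j_{n/2-1,1}^2,\qquad m=1,2,\dots,
\end{equation}
where $j_{\nu,1}$ is the first positive zero of $J_\nu$. A union of $m$ disjoint equal balls gives equality. Ashbaugh and Benguria proved (\ref{eq:conj}) for $m=1$ \cite{AB92} and for $m=2,3$ \cite{AB91}, \cite{AB93}, and they carried the case $m=1$ over to a hemisphere of $\SS^n$ \cite{AB01}. Recently the case $m=4$ was obtained by Song and Zhang \cite{SZ} and by Shi \cite{Shi}, and the case $n=2$ by Huang, Song, Zhou, and Zou \cite{HSZZ}. For $n\ge3$ and $m\ge5$ we know of no published constant smaller than that in (\ref{eq:ppw}).

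Let $-a=-2.338\ldots$ be the first zero of the Airy function $\Ai$. The expansion of $j_{\nu,1}$ for large order \cite[9.5.14]{AS} gives
\begin{equation}\label{eq:Kn}
K_n=1+\frac4n-\frac{c_*}{n^{5/3}}+O(n^{-2}),\qquad c_*=\frac{2^{10/3}a}{3}=7.855\ldots .
\end{equation}
In high dimensions, therefore, what the conjecture adds to (\ref{eq:ppw}) is, to leading order, the term $-c_*n^{-5/3}$. Our purpose is to obtain this term uniformly in $m$.

The proofs for $m=1$ in \cite{AB92} and \cite{AB01} choose a center of mass and then compare with a ball about that center. For general $m$ there are $nm$ orthogonality conditions, while a center has only $n$ coordinates. The original argument of \cite{PPW} meets all the conditions by projection, but it leaves no center about which to compare. We resolve this by reading the coefficients of that projection as the coordinates of a center. The ingredients are as follows.

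\begin{enumerate}
\item A center of mass $X=(X_1,\dots,X_n)$ made of symmetric $m\times m$ matrices (Section 2). The squared distance from it, $Q(x)=\sum_j(x_j-X_j)^2$, is a matrix--valued function on $\RR^n$.

\item A one--dimensional inequality built from the Airy function (Section 3). It takes the place of Bessel functions and of Chiti's comparison argument.

\item A calculus for functions of $Q$ (Section 4). The matrices $X_j$ can be far from commuting. We show that functions of $Q$, on the scale $n^{1/3}$, nevertheless obey the ordinary rules of differentiation when averaged over the first $m$ eigenfunctions. The errors do not depend on $m$.

\item For the bound valid at all indices, a second center of mass, this time a point, obtained from Bott periodicity (Sections 2 and 5).
\end{enumerate}

The matrices $X_j$ are the projected position operators used in the theory of Wannier functions \cite{MV}. The use of a nonnegative multiplier in the eigenvalue equation in place of rearrangement is close to the energy identities of Li, Tang, and Zhang \cite{LTZ} and of \cite{SZ}. Item 4 extends the planar winding number argument of \cite{HSZZ}, in the spirit of the index arguments of Vafa and Witten \cite{VW}. Item 3 appears to be new.

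We now state the results. No regularity or connectedness is assumed of $\Omega$.

\begin{thm}\label{thm:1}
For every $c<c_*$ there exist $\kappa>0$ and $n_0$ with the following property. If $n\ge n_0$, $\Omega\subset\RR^n$ is bounded and open, and $\lambda_m\le(1+\kappa)\lambda_1$, then
\begin{equation}\label{eq:main}
\frac{\lambda_{m+1}}{\lambda_m}\le1+\frac4n-\frac{c}{n^{5/3}} .
\end{equation}
\end{thm}

The hypothesis holds automatically for exponentially many indices. This gives the asymptotic form of the conjecture.

\begin{thm}\label{thm:2}
For every $c<c_*$ there is a $\kappa'>0$ such that, for all large $n$, (\ref{eq:main}) holds for every bounded open $\Omega\subset\RR^n$ and every $m\le e^{\kappa'n}$. In particular, if $M_n\ge1$ and $\log M_n=o(n)$, then
$$
\sup_{m\le M_n}\ \sup_{\Omega\subset\RR^n}\ \frac{\lambda_{m+1}(\Omega)}{\lambda_m(\Omega)}=K_n+o(n^{-5/3}).
$$
\end{thm}

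Finally, at some cost in the constant, every restriction on $m$ can be removed.

\begin{thm}\label{thm:3}
For all sufficiently large $n$, every bounded open $\Omega\subset\RR^n$, and every $m\ge1$,
$$
\frac{\lambda_{m+1}}{\lambda_m}\le1+\frac4n-\frac{6}{n^{5/3}} .
$$
\end{thm}

Unions of balls show that Theorems \ref{thm:1} and \ref{thm:2} are false for $c>c_*$, whatever the value of $m$. They are not the only asymptotically extremal examples. For fixed $\ell$ and large $n$, the eigenvalues of a single ball belonging to harmonics of degrees $\ell$ and $\ell+1$ are consecutive, and their ratio is $K_{n+2\ell}=K_n+O(n^{-2})$. So near--extremal spectra need not come from separated wells, and any proof has to treat both kinds of example at once.

Our results fall short of (\ref{eq:conj}) in two respects. The error $o(n^{-5/3})$ is not eliminated. And when $\lambda_m/\lambda_1$ stays away from $1$, which requires $m$ to be exponentially large in $n$, we obtain the constant $6$ and not $c_*$.

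\section{Two ``center of mass'' results for $m$ eigenfunctions}

Fix $m$, and assume $\lambda_{m+1}>\lambda_m$, since otherwise there is nothing to prove. Dilate $\Omega$ and define $D$ and $\e$ so that
\begin{equation}\label{eq:norm}
\lambda_{m+1}-\lambda_m=2,\qquad \lambda_m=\frac n2+D,\qquad \e=(2n)^{-1/3}.
\end{equation}
Then $n=\frac12\e^{-3}$ and $\lambda_{m+1}/\lambda_m=1+4/(n+2D)$. Hence, for fixed $J>0$,
\begin{equation}\label{eq:convert}
\e D\ge J\quad\Longrightarrow\quad \frac{\lambda_{m+1}}{\lambda_m}\le1+\frac4n-\frac{2^{10/3}J}{n^{5/3}}+O(n^{-7/3}).
\end{equation}
The constant $c_*$ corresponds to $J=a/3=0.779\ldots$. Our task is to bound $\e D$ from below, so we may and do assume throughout that
\begin{equation}\label{eq:small}
\e D\le1,\qquad n\ge4 .
\end{equation}
In particular $D\le n/2$ and $\lambda_m\le\e^{-3}$.

Let $u_1,u_2,\dots$ be real orthonormal eigenfunctions, and put
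$$
U=m^{-1/2}(u_1,\dots,u_m)^{\mathsf T}\in H^1_0(\Omega;\RR^m),\qquad \Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_m).
$$
Thus $-\Delta U=\Lambda U$ and $\|U\|=1$. Norms and inner products are those of $L^2(\Omega;\CC^m)$, the inner product being linear in its second argument. For a matrix function $A(x)$ we write $\la A\ra=\la U,AU\ra$. For a family $A=(A_1,\dots,A_n)$ we write $\|AU\|^2=\sum_j\|A_jU\|^2$. Define
\begin{equation}\label{eq:y}
(X_j)_{ik}=\int_\Omega x_ju_iu_k\,dx\quad(i,k\le m),\qquad y_j(x)=x_jI-X_j,\qquad Q=\sum_{j=1}^ny_j^2 .
\end{equation}
These are real symmetric $m\times m$ matrices. Every component of $y_jU$ is orthogonal to $u_1,\dots,u_m$, and this is the sense in which $X$ is a center of mass. For $m=1$ it is the ordinary center of mass of $u_1^2$.

We shall often use the following integration by parts. If $A(x)$ is smooth and Hermitian, then
\begin{equation}\label{eq:parts}
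2\Re\la\partial_jU,AU\ra=-\la\partial_jA\ra .
\end{equation}
Consequently, for a smooth Hermitian family,
\begin{equation}\label{eq:square}
\|(\partial+A)U\|^2=\la\Lambda\ra+\sum_j\la A_j^2\ra-\sum_j\la\partial_jA_j\ra .
\end{equation}

\begin{thm}\label{thm:cm1}{\bf (Matrix center of mass)} We have $D\ge0$ and
\begin{equation}\label{eq:cm}
\la Q\ra\le\frac n2,\qquad \|(\partial+y)U\|^2\le D,\qquad \|(\lambda_m-\Lambda)U\|^2\le\frac{8D}n .
\end{equation}
Moreover there are measurable real scalar functions $v_1,\dots,v_n$ such that $Z_j=y_j-v_jI$ satisfies
\begin{equation}\label{eq:Z}
\|ZU\|\le\sqrt D+\sqrt{\lambda_m-\lambda_1}.
\end{equation}
\end{thm}

\begin{proof}
Since $\int|\nabla(x_ju_i)|^2-\lambda_i\int x_j^2u_i^2=1$, we have
$$
\sum_{k=1}^\infty(\lambda_k-\lambda_i)\Big(\int x_ju_iu_k\Big)^2=1 .
$$
Sum over $i\le m$. The terms with $k\le m$ cancel by antisymmetry, and in the others $\lambda_k-\lambda_i\ge2$. Thus $2\|y_jU\|^2\le1$, which gives $\la Q\ra\le n/2$. This is the argument of \cite{PPW}. By (\ref{eq:square}),
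$$
0\le\|(\partial+y)U\|^2=\la\Lambda\ra+\la Q\ra-n\le D .
$$

Next we use Yang's inequality (see \cite{A02}, \cite{HS}),
$$
\sum_{i\le m}(\lambda_{m+1}-\lambda_i)^2\le\frac4n\sum_{i\le m}(\lambda_{m+1}-\lambda_i)\lambda_i .
$$
With $d_i=\lambda_m-\lambda_i\ge0$ it implies $\sum(2+d_i)(d_i-4D/n)\le0$. As $4D/n\le2$, we get $\sum d_i^2\le8Dm/n$. This is the last inequality in (\ref{eq:cm}).

Finally let $v_j=-\partial_j|U|/|U|$ where $U\ne0$, and $v_j=0$ elsewhere. The scalar function $|U|$ lies in $H^1_0(\Omega)$ and has norm one, so
$$
\|(\partial+v)U\|^2=\int|\nabla U|^2-\int\big|\nabla|U|\big|^2\le\lambda_m-\lambda_1 .
$$
Since $ZU=(\partial+y)U-(\partial+v)U$, (\ref{eq:Z}) follows.
\end{proof}

The second result is needed only for Theorem \ref{thm:3}. Let $\gamma_1,\dots,\gamma_n$ be Hermitian matrices with $\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}$, acting irreducibly on a complex vector space $S$. For $\omega\in\SS^{n-1}$ put $\hat\omega=\sum\omega_j\gamma_j$, so that $\hat\omega^2=1$. Let $E=\operatorname{span}\{u_1,\dots,u_m\}$.

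\begin{thm}\label{thm:cm2}{\bf (Spinor center of mass)}
Let $G$ be continuous and bounded on $(0,\infty)$ and equal to a positive constant for large arguments. There exist $p\in\RR^n$ and a nonzero $u\in E\otimes S$ such that, with $x=p+r\omega$, the function $G(r)\hat\omega u$ is orthogonal to $E\otimes S$.
\end{thm}

\begin{proof}
Let $A(p)$ be the compression to $E\otimes S$ of multiplication by $G(r)\hat\omega$. It is Hermitian, and it is continuous in $p$ by dominated convergence. As $|p|\to\infty$ it approaches $-G(\infty)\,I\otimes\hat\eta$ uniformly in $\eta=p/|p|$. Suppose that $A(p)$ is invertible for every $p$.

If $n$ is odd, the negative eigenspaces of $A(p)$ form a vector bundle over $\RR^n$, which is necessarily trivial. On a large sphere this bundle is isomorphic to the sum of $m$ copies of the bundle $\ker(\hat\eta-1)$. But the reduced class of the latter generates $\widetilde K(\SS^{n-1})\cong\mathbb Z$ \cite{ABS}, a contradiction.

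If $n$ is even, then $S=S^+\oplus S^-$ and each $\gamma_j$ interchanges the summands. The block of $-A(p)$ mapping $E\otimes S^+$ to $E\otimes S^-$ is invertible throughout a large ball. On the boundary it is homotopic, through invertible maps, to the sum of $m$ copies of $\hat\eta:S^+\to S^-$. This last map defines a generator of $K(B^n,\SS^{n-1})\cong\mathbb Z$ \cite{ABS}, and again we have a contradiction.

Hence some $A(p)$ has a nonzero kernel.
\end{proof}

\section{Properties of the Airy function and the multipliers $h$ and $\zeta$}

Both of our arguments lead to the differential expression
\begin{equation}\label{eq:P}
\mathcal P[h,\zeta](t)=(1-h)t+(h\zeta)'-h\zeta^2-\tfrac12h'',\qquad t\in\RR,
\end{equation}
and we want to make it uniformly as large as possible. Call $(h,\zeta)$ \emph{admissible} if $\zeta\in C_c^\infty(\RR)$, $h$ is smooth, $h$ equals a constant $h_->1$ near $-\infty$ and a constant $h_+\in(0,1)$ near $+\infty$, and $h\ge h_+$ everywhere.

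\begin{thm}\label{thm:airy}
\emph{(i)} For every $J<a/3$ there is an admissible pair with $\mathcal P[h,\zeta]\ge J$ on $\RR$.

\emph{(ii)} There is an admissible pair with $h_+>1/2$ and $\mathcal P[h,\zeta]\ge0.61$ on $\RR$.
\end{thm}

\begin{proof}
It suffices to construct $h\in C^{1,1}$ and a Lipschitz $\zeta$ with the other required properties and with a slightly larger lower bound almost everywhere. Indeed, $\mathcal P$ is linear in $h''$ and $\zeta'$ with continuous coefficients, so mollification lowers the bound by as little as we please.

Let $\psi(t)=\Ai(-t)$. Then $\psi''=-t\psi$ and $\psi>0$ on $(-\infty,a)$. Put $\zeta_0=-\psi'/\psi$. Differentiation verifies that
\begin{equation}\label{eq:moments}
\int_{-\infty}^t\psi^2=t\psi^2+\psi'^2,\qquad
\int_{-\infty}^t\tau\psi^2\,d\tau=\tfrac13\big(t^2\psi^2+t\psi'^2-\psi\psi'\big).
\end{equation}
The first formula shows that $\zeta_0'=t+\zeta_0^2>0$. For $s<a$ the mean of $t$ with respect to $\psi^2dt$ on $(-\infty,s)$ is
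\begin{equation}\label{eq:mu}
\mu(s)=\frac s3+\frac{\zeta_0(s)}{3\,(s+\zeta_0(s)^2)} .
\end{equation}
Clearly $\mu(s)<s$, and $\mu(s)\to a/3$ as $s\to a$.

\emph{Construction for $t\le s$.} Fix $s\in(0,a)$ and $\theta\in(0,1)$. For large $M$ let
$$
\psi_M(t)=\Ai(-t)-\frac{\Ai'(M)}{\Bi'(M)}\Bi(-t),
$$
so that $\psi_M'(-M)=0$. By the standard asymptotics of $\Ai$ and $\Bi$, the difference $\psi_M-\psi$ tends to zero on $[-M,s]$ faster than any power of $1/M$, and it tends to zero in $C^1$ on compact sets. Also $\psi_M>0$ on $[-M,s]$ for large $M$. So the mean $\mu_M$ of $t$ with respect to $\psi_M^2dt$ on $[-M,s]$ tends to $\mu(s)$. On $[-M,s]$ define $\zeta$ and $h$ by
$$
\zeta=-\frac{\psi_M'}{\psi_M},\qquad \psi_M^2h'=2\int_{-M}^t(\tau-\mu_M)\psi_M^2\,d\tau,\qquad h(s)=\theta .
$$
Then $h'\le0$ and $h'(-M)=h'(s)=\zeta(-M)=0$. Since $\zeta'-\zeta^2=t$,
$$
\mathcal P=t+h'\zeta-\tfrac12h''=t-\frac{(\psi_M^2h')'}{2\psi_M^2}=\mu_M\qquad\text{on }[-M,s].
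$$
By (\ref{eq:moments}), as $M\to\infty$ the function $h'$ converges locally uniformly to the derivative of $2(t/3-\mu(s))\zeta_0(t)$. This last function tends to $+\infty$ as $t\to-\infty$. Therefore $h(-M)-\theta\to\infty$. For $t\le-M$ put $h=h(-M)$ and $\zeta=0$. There $\mathcal P=(h(-M)-1)|t|\ge\mu_M$ once $M$ is large. Note that $\zeta$, $\mu_M$, and the choice of $M$ do not depend on $\theta$.

\emph{Construction for $t\ge s$.} Here we put $h=\theta$, so that
\begin{equation}\label{eq:right}
\mathcal P=(1-\theta)t+\theta(\zeta'-\zeta^2).
\end{equation}
For (i), choose $s$ with $\mu(s)>J$ and then $M$ with $\mu_M>J$. Let $\zeta$ pass linearly to zero on $[s,s+1]$ and vanish afterwards. Since $s>\mu(s)>J$, the infimum of (\ref{eq:right}) exceeds $J$ if $\theta$ is small.

For (ii), take $s=3/2$ and $J=0.612$. From the tabulated values \cite[Table 10.11]{AS}
$$
\Ai(-1.5)=0.46425\ldots,\quad \Ai'(-1.5)=0.30918\ldots,\quad -\Ai'(0)/\Ai(0)=0.729\ldots
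$$
we find $0.665<\zeta_0(s)<0.667$ and $\mu(s)>0.614$. Thus $\mu_M>J$ and $0<\zeta(s)<0.667$ for large $M$. Continue $\zeta$ beyond $s$ as the solution of $\mathcal P=J$. For $\theta=1/2$ this solution is $\zeta=-\phi'/\phi$, where $\phi''=(t-2J)\phi$ and $\phi(s)=1$. Since $\zeta_0$ is increasing, so is $-\Ai'/\Ai$ on $[0,\infty)$. As $s-2J>0$, it follows that
$$
\zeta(s)<0.729<-\Ai'(s-2J)/\Ai(s-2J).
$$
Hence the Wronskian of $\Ai(t-2J)$ and $\phi$ is positive, so $\phi$ stays positive and tends to infinity. Thus $\zeta$ has a first zero $t_1>s$, and $\zeta'(t_1)=2J-t_1<0$. This zero persists when $\theta$ is slightly larger than $1/2$. Put $\zeta=0$ beyond it, where $\mathcal P\ge(1-\theta)s>J$.
\end{proof}

For the matrix calculus we need multipliers with integrable Fourier transforms. Let $\mathcal A$ be the set of functions $\varphi(t)=\int e^{ist}\,d\hat\varphi(s)$, where $\hat\varphi$ is a complex measure with $\int(1+|s|)^N\,d|\hat\varphi|<\infty$ for every $N$. This is an algebra, closed under differentiation, which contains the constants and $C_c^\infty(\RR)$.

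\begin{lemma}\label{lem:mult}
For every $J<a/3$ there are real functions $k\in\mathcal A$ and $\zeta\in C_c^\infty(\RR)$ such that, with $h=k^2$, the functions $th'$ and $th''$ are bounded and $\mathcal P[h,\zeta]\ge J$ on $\RR$.
\end{lemma}

\begin{proof}
Start from the pair of Theorem \ref{thm:airy}(i). Let $\chi$ be smooth, with $0<\chi\le1$, $\chi(x)=1$ for $x\le2$, and $\chi(x)=x^{-1/2}$ for large $x$. For a large $L$ put $k=\sqrt h$ on $[-L,L]$ and
$$
k(t)=1+\big(\sqrt{h_\pm}-1\big)\chi(|t|/L)\qquad\text{for }\pm t\ge L .
$$
For $|t|\ge L$ we have $\zeta=0$, $(k^2)''=O(L^{-2})$, and $(1-k^2)t\ge c_1L$ with $c_1>0$ independent of $L$. So $\mathcal P[k^2,\zeta]\ge J$ everywhere if $L$ is large. A dyadic partition of unity writes $k-1$ as a function in $C_c^\infty$ plus a series $\sum_{i\ge i_0}2^{-i/2}\varphi(2^{-i}t)$ with a fixed $\varphi\in C_c^\infty$. Hence $k\in\mathcal A$. The bounds on the derivatives are clear.
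\end{proof}

\section{Commutation properties of $y$ and $Q$}

Define the real symmetric matrix function $T$ and the unitary matrix functions $W_s$ by
\begin{equation}\label{eq:T}
T=\e(Q+\lambda_m-n),\qquad W_s=e^{isT}\quad(s\in\RR).
\end{equation}
Equivalently $Q=n/2-D+T/\e$. Since $\partial_jT=2\e y_j$, Duhamel's formula gives
\begin{equation}\label{eq:duh}
\partial_jW_s=2i\e\int_0^sW_\sigma y_jW_{s-\sigma}\,d\sigma .
\end{equation}
If the $X_j$ commuted, $y_j$ would commute with $W_s$. We first show that on $U$ the commutator is of order $\e^{-1/2}$, whereas the bound for $\|yU\|$ itself is of order $\e^{-3/2}$.

\begin{lemma}\label{lem:comm}
For all real $s$, $\ \|[y,W_s]U\|\le(2+8|s|)\,\e^{-1/2}$.
\end{lemma}

\begin{proof}
Let $y_j(s)=W_{-s}y_jW_s$, and put
$$
\delta(s)=\|[y,W_s]U\|=\|(y(s)-y)U\|,\qquad \delta^*(s)=\sup_{|\sigma|\le|s|}\delta(\sigma).
$$
The matrices $y_j(s)$ are Hermitian, and $\sum_jy_j(s)^2=Q$ because $W_s$ commutes with $Q$. In particular $\|y(s)U\|^2=\la Q\ra\le\frac14\e^{-3}$, so $\delta^*$ is finite. By (\ref{eq:duh}),
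$$
\partial_jy_j(s)=I+[y_j(s),W_{-s}\partial_jW_s]=I+2i\e\int_0^s[y_j(s),y_j(\sigma)]\,d\sigma .
$$
For $|\sigma|\le|s|$,
\begin{align*}
\Big|\sum_j\la[y_j(s),y_j(\sigma)]\ra\Big|
&=2\,\Big|\Im\sum_j\la y_j(s)U,(y_j(\sigma)-y_j(s))U\ra\Big|\\
&\le2\e^{-3/2}\delta^*(s).
\end{align*}
Applying (\ref{eq:square}) with $A=y(s)$, we obtain
$$
\|(\partial+y(s))U\|^2\le D+4|s|\e^{-1/2}\delta^*(s).
$$
Now $\delta(s)\le\|(\partial+y)U\|+\|(\partial+y(s))U\|$. With (\ref{eq:cm}) and $D\le1/\e$ this yields
$$
\delta^*(s)^2\le4\e^{-1}+8|s|\e^{-1/2}\delta^*(s),
$$
and the lemma follows.
\end{proof}

Used directly, Lemma \ref{lem:comm} would produce errors of the same order as the effect we are trying to detect. The next lemma gains the small factor
\begin{equation}\label{eq:theta}
\vartheta=\e^{3/2}\sqrt{\lambda_m-\lambda_1}+\e .
\end{equation}

\begin{lemma}\label{lem:contr}
There is an absolute constant $C$ such that, for all real $r,s,t$,
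$$
\Big|\sum_j\la W_ry_jW_sy_jW_t\ra-\la W_{r+s+t}Q\ra\Big|\le C(1+|r|+|s|+|t|)^2\,\vartheta\,\e^{-2}.
$$
\end{lemma}

\begin{proof}
Since $W_s$ commutes with $Q=\sum y_j^2$, and since $y_j-Z_j=v_jI$ is scalar,
$$
\sum_jy_jW_sy_j-W_sQ=-\tfrac12\sum_j[y_j,[y_j,W_s]]=-\tfrac12\sum_j[Z_j,[y_j,W_s]].
$$
The quantity to be estimated is therefore at most
$$
\tfrac12\|ZW_{-r}U\|\,\|[y,W_s]W_tU\|+\tfrac12\|[y,W_{-s}]W_{-r}U\|\,\|ZW_tU\| .
$$
The identity $[y_j,W_s]W_t=[y_j,W_{s+t}]-W_s[y_j,W_t]$ and Lemma \ref{lem:comm} give
$$
\|[y,W_s]W_tU\|\le C(1+|s|+|t|)\,\e^{-1/2}.
$$
The identity $Z_jW_t=W_tZ_j+[y_j,W_t]$, together with (\ref{eq:Z}) and Lemma \ref{lem:comm}, gives
$$
\|ZW_tU\|\le C(1+|t|)\,\vartheta\,\e^{-3/2}.
$$
The other two factors are bounded in the same way.
\end{proof}

From now on a function $\varphi\in\mathcal A$ appearing inside $\la\ \ra$, or acting on $U$, stands for the smooth matrix function $\varphi(T(x))=\int W_s\,d\hat\varphi(s)$. The operators $\partial_j$ and $\Delta$ act on $x$, while a prime denotes the derivative of $\varphi$ as a function on $\RR$.

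\begin{thm}\label{thm:calc}
For $\alpha,\beta,\gamma\in\mathcal A$,
\begin{align}
\sum_j\la\alpha\,y_j\,\beta\,y_j\,\gamma\ra&=\la\alpha\beta\gamma Q\ra+O(\vartheta\e^{-2}),\label{eq:r1}\\
\sum_j\la\alpha\,y_j\,\partial_j\beta\ra&=2\e\la\alpha\beta'Q\ra+O(\vartheta\e^{-1}),\label{eq:r2}\\
\la\Delta\beta\ra&=2\e n\la\beta'\ra+4\e^2\la\beta''Q\ra+O(\vartheta).\label{eq:r3}
\end{align}
The implied constants depend only on bounds for the moments of order at most four of $|\hat\alpha|$, $|\hat\beta|$, $|\hat\gamma|$. They do not depend on $n$, $m$, or $\Omega$.
\end{thm}

\begin{proof}
Formula (\ref{eq:r1}) is Lemma \ref{lem:contr} integrated against $\hat\alpha\otimes\hat\beta\otimes\hat\gamma$. By (\ref{eq:duh}) and the same lemma,
$$
\sum_j\la W_ry_j\partial_jW_s\ra=2i\e s\la W_{r+s}Q\ra+O\big((1+|r|+|s|)^3\vartheta\e^{-1}\big),
$$
which integrates to (\ref{eq:r2}). Differentiating (\ref{eq:duh}) once more gives
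$$
\Delta W_s=2i\e ns\,W_s+2(2i\e)^2\sum_j\int_0^s\!\!\int_0^\sigma W_\tau y_jW_{\sigma-\tau}y_jW_{s-\sigma}\,d\tau\,d\sigma .
$$
Hence
$$
\la\Delta W_s\ra=2\e n(is)\la W_s\ra+4\e^2(is)^2\la W_sQ\ra+O\big((1+|s|)^4\vartheta\big),
$$
which integrates to (\ref{eq:r3}).
\end{proof}

\begin{rem}
The hypothesis $\lambda_m\le(1+\kappa)\lambda_1$ of Theorem \ref{thm:1} serves only to make $\vartheta$ small. The conclusion would follow for all $m$ if one could prove that (\ref{eq:small}) by itself forces $\|(\partial+v)U\|^2=o(n)$.
\end{rem}

\section{A comparison argument for spinors}

In this section we prove Theorem \ref{thm:3}. Multiplication by $\hat\omega$ produces a spin--orbit term of indefinite sign, and the following lemma controls it. Let $\nabla^S$ be the gradient on $\SS^{n-1}$.

\begin{lemma}\label{lem:so}
For $f\in H^1(\SS^{n-1};S)$,
$$
\int_{\SS^{n-1}}|\nabla^S(\hat\omega f)|^2\le\Big(1+\frac2{n-1}\Big)\int_{\SS^{n-1}}|\nabla^Sf|^2+(n-1)\int_{\SS^{n-1}}|f|^2 .
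$$
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the nonnegative Laplacian on $\SS^{n-1}$. The product rule gives
$$
\hat\omega\mathcal L\hat\omega=\mathcal L+(n-1)-2\sum_{j<k}\gamma_j\gamma_k\big(\omega_j\nabla^S_k-\omega_k\nabla^S_j\big).
$$
Infinitesimal rotations commute with $\mathcal L$, so this operator preserves the $S$--valued spherical harmonics of each degree. It is thus enough to take $f$ of degree $\ell$. Then $\hat\omega f$ has degree at most $\ell+1$ and $|\hat\omega f|=|f|$. So the left side is at most $(\ell+1)(\ell+n-1)\int|f|^2$. Finally
$$
(\ell+1)(\ell+n-1)=\ell(\ell+n-2)+2\ell+n-1,
$$
and $2\ell\le\frac2{n-1}\,\ell(\ell+n-2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Since $2^{10/3}\cdot0.6>6$, it suffices by (\ref{eq:convert}) to show that $0\le\e D\le0.6$ is impossible for large $n$. Assume these inequalities hold, and let $(h,\zeta)$ be the pair of Theorem \ref{thm:airy}(ii). Put $\nu=(n-2)/2$ and $\rho=4\e^2$. Define $t=t(r)$ by
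$$
r^2=\frac{\nu^2}{\lambda_m}\,e^{\rho t},
$$
and regard $h$ and $\sigma=(1+4h/n)^{1/2}$ as functions of $r$.

Apply Theorem \ref{thm:cm2} with $G=1/\sigma$, and move the origin to the point $p$ it provides. Write the resulting spinor as $u=\sigma w$, and let $q_\lambda(f)=\int(|\nabla f|^2-\lambda|f|^2)$. By Hardy's inequality $\hat\omega w\in H^1_0(\Omega;S)$. This function is orthogonal to $E\otimes S$, while $\sigma w\in E\otimes S$. Therefore
\begin{equation}\label{eq:sign}
q_{\lambda_m}(\sigma w)-q_{\lambda_{m+1}}(\hat\omega w)\le0 .
\end{equation}
We shall show that the left side is positive.

We have
$$
\int|\nabla(\sigma w)|^2=\int\big(\sigma^2|\nabla w|^2-\sigma\Delta\sigma\,|w|^2\big),\qquad
\sigma\Delta\sigma\le\tfrac12\Delta(\sigma^2)=\tfrac2n\Delta h .
$$
Because $h\ge h_+>1/2$, we also have $\sigma^2\ge1+2/(n-1)$ for large $n$. By Lemma \ref{lem:so} the angular derivatives then contribute a nonnegative amount to the left side of (\ref{eq:sign}). So $n/4$ times that side is at least
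\begin{equation}\label{eq:rad}
\int_{\RR^n}\Big\{h|\partial_rw|^2+\Big(-\tfrac12\Delta h-\lambda_mh+\frac n2-\frac{n(n-1)}{4r^2}\Big)|w|^2\Big\}\,dx .
\end{equation}
Substitute $w=r^{-\nu}\phi(t,\omega)$. The terms containing first derivatives of $h$ cancel after an integration by parts, and (\ref{eq:rad}) becomes
\begin{equation}\label{eq:rad2}
\frac1{2\e^2}\int_{\SS^{n-1}}\int_{\RR}\Big\{h|\partial_t\phi|^2+\big(V_n-\tfrac12h''\big)|\phi|^2\Big\}\,dt\,d\omega,
\end{equation}
where primes denote $t$--derivatives and
$$
V_n=4\e^4\Big[\nu^2(1-h)(e^{\rho t}-1)-\frac{2D\nu^2}{n+2D}\,e^{\rho t}+\nu^2-\frac{n(n-1)}4\Big].
$$
The integrations by parts are justified by Hardy's inequality and the density of $C_c^\infty(\RR^n\setminus\{0\})$ in $H^1(\RR^n)$.

Now $4\e^4\nu^2=(1-2/n)^2/\rho$ and $2D/(n\rho)=\e D\le0.6$. Hence
$$
V_n\ge\widetilde V_n:=\Big(1-\frac2n\Big)^2(1-h)\,\frac{e^{\rho t}-1}\rho-0.6\,e^{\rho t}-3\e^4n .
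$$
Choose $M$ so that $h'$ and $\zeta$ are supported in $(-M,M)$. On $[-M,M]$ the function $\widetilde V_n$ converges uniformly to $(1-h)t-0.6$ as $n\to\infty$. For large $n$ it is increasing on $[M,\infty)$, where $h=h_+<1$, and decreasing on $(-\infty,-M]$, where $h=h_->1$. Since $\mathcal P[h,\zeta]\ge0.61$, we conclude that for large $n$
$$
V_n+(h\zeta)'-h\zeta^2-\tfrac12h''\ge0.005\qquad\text{on }\RR .
$$
Expanding $\int h|\partial_t\phi+\zeta\phi|^2dt\ge0$ gives
$$
\int h|\partial_t\phi|^2dt\ge\int\big((h\zeta)'-h\zeta^2\big)|\phi|^2dt .
$$
Thus (\ref{eq:rad2}) is strictly positive, which contradicts (\ref{eq:sign}).
\end{proof}

\begin{rem}
It is the spin--orbit term that forces $h>1/2$ here, and with it the loss in the constant. With the matrix center no such term arises, and $h$ may be taken arbitrarily small.
\end{rem}

\section{The main result}

We now combine Sections 2, 3, and 4.

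\begin{proof}[Proof of Theorem \ref{thm:1}]
Fix $J<a/3$, and let $k$, $h=k^2$, and $\zeta$ be as in Lemma \ref{lem:mult}. All implied constants below depend only on $J$. Put
$$
f=1+\e\zeta,\qquad g=kf,\qquad z=f^2-1=2\e\zeta+\e^2\zeta^2 .
$$
The functions $g$ and $z/\e$ belong to $\mathcal A$, with moments bounded independently of $\e$. As in Section 4, all these functions are evaluated at $T$, and so they are real symmetric matrices.

We start from the trivial inequality
$$
0\le\sum_j\|k\,\partial_jU+f\,y_j\,g\,U\|^2 .
$$
Since $kf=g$ and $gy_jg$ is symmetric, (\ref{eq:parts}) turns this into
\begin{equation}\label{eq:start}
0\le\sum_j\|k\,\partial_jU\|^2-\sum_j\la\partial_j(gy_jg)\ra+\sum_j\la g\,y_jf^2y_j\,g\ra .
\end{equation}
We evaluate the three sums in turn.

For the first, test $-\Delta U=\Lambda U$ against $hU\in H^1_0(\Omega;\RR^m)$. With (\ref{eq:parts}) this gives
$$
\sum_j\|k\,\partial_jU\|^2=\la hU,\Lambda U\ra+\tfrac12\la\Delta h\ra .
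$$
By (\ref{eq:cm}), $\la hU,\Lambda U\ra=\lambda_m\la h\ra+O(\e)$. So by (\ref{eq:r3}),
\begin{equation}\label{eq:s1}
\sum_j\|k\,\partial_jU\|^2=\la\lambda_mh+\e nh'+2\e^2h''Q\ra+O(\vartheta).
\end{equation}
For the second, (\ref{eq:r2}) gives
\begin{equation}\label{eq:s2}
\begin{split}
\sum_j\la\partial_j(gy_jg)\ra&=n\la g^2\ra+2\sum_j\la g\,y_j\,\partial_jg\ra\\
&=\la ng^2+2\e(g^2)'Q\ra+O(\vartheta\e^{-1}).
\end{split}
\end{equation}
For the third, write $f^2=1+z$. The term $1$ contributes exactly $\la g^2Q\ra$, and (\ref{eq:r1}) applies with $\beta=z/\e$. Thus
\begin{equation}\label{eq:s3}
\sum_j\la g\,y_jf^2y_j\,g\ra=\la g^2(1+z)Q\ra+O(\vartheta\e^{-1}).
\end{equation}

Everything on the right of (\ref{eq:s1})--(\ref{eq:s3}) is a function of the single matrix $T$, so we may now compute as with scalars. Insert these formulas into (\ref{eq:start}), and use $g^2=h(1+z)$ and $Q+\lambda_m-n=T/\e$. The result is
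\begin{equation}\label{eq:collect}
0\le\Big\la\frac{hT}\e+(2Q-n)(hz-\e h')+Q\big(hz^2-2\e(hz)'+2\e^2h''\big)\Big\ra+O(\vartheta\e^{-1}).
\end{equation}
Here $2Q-n=2(T-\e D)/\e$ and $0\le\e D\le1$. Since $\zeta$ has compact support and $th'$ is bounded, the second term inside the brackets is $O(1)$ in operator norm. Since
$$
Q=\tfrac14\e^{-3}+(T-\e D)/\e
$$
and $th''$ is bounded, the third term equals
$$
\e^{-1}\big(h\zeta^2-(h\zeta)'+\tfrac12h''\big)+O(1).
$$
Multiplying (\ref{eq:collect}) by $\e$ and recalling that $\e\le\vartheta$, we obtain
$$
\la hT\ra\ge\la(h\zeta)'-h\zeta^2-\tfrac12h''\ra-O(\vartheta).
$$
Add $\la(1-h)T\ra$ to both sides. By (\ref{eq:P}), Lemma \ref{lem:mult}, and the spectral theorem for $T(x)$,
$$
\la T\ra\ge\la\mathcal P[h,\zeta]\ra-O(\vartheta)\ge J-O(\vartheta).
$$
On the other hand, $\la Q\ra\le n/2$ says that $\la T\ra\le\e(\lambda_m-n/2)=\e D$. We have proved
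\begin{equation}\label{eq:final}
\e D\ge J-C(J)\,\vartheta .
\end{equation}

If $\lambda_m\le(1+\kappa)\lambda_1$, then $\lambda_m-\lambda_1\le\kappa\lambda_m\le\kappa\e^{-3}$, and so $\vartheta\le\sqrt\kappa+\e$. Given $c<c_*$, choose $0<J_1<J<a/3$ with $2^{10/3}J_1>c$. Then choose $\kappa$ and $n_0$ so that $C(J)(\sqrt\kappa+\e)\le J-J_1$ for $n\ge n_0$. By (\ref{eq:final}) we have $\e D\ge J_1$. This also holds trivially when $\e D>1$, the case set aside in (\ref{eq:small}). After enlarging $n_0$, (\ref{eq:convert}) gives (\ref{eq:main}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Ashbaugh and Benguria \cite{AB94} proved that $\lambda_{2^r}/\lambda_1\le K_n^r$ for bounded domains and all integers $r\ge0$. The inequality extends to open sets on applying it to a component that attains $\lambda_1$. Since $K_n\le1+4/n$, for $m\le e^{\kappa'n}$ we get
$$
\frac{\lambda_m}{\lambda_1}\le\Big(1+\frac4n\Big)^{\lceil\log_2m\rceil}\le\exp\Big(\frac{4\kappa'}{\log2}+\frac4n\Big).
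$$
This is at most $1+\kappa$ if $\kappa'$ is small and $n$ is large, and then Theorem \ref{thm:1} applies.

If $\log M_n=o(n)$, it follows that for every $c<c_*$ the supremum in the theorem is eventually at most $1+4/n-cn^{-5/3}$. It is at least $K_n$, as we see by taking $m=1$ and $\Omega$ a ball. In view of (\ref{eq:Kn}), the proof is complete.
\end{proof}

\end{document}
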